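\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\sph}{\widehat{\mathbb{C}}}
\newcommand{\crit}{\mathcal{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Bu}{\mathcal{B}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\theoremstyle{plain}
\newtheorem{MainThe}{Theorem}
\renewcommand{\theMainThe}{\Alph{MainThe}}
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Cor}{Corollary}[section]
\newtheorem{Cla}{Claim}[section]
\newtheorem*{Problem}{Problem}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}{Remark}[section]
\numberwithin{equation}{section}

\title{Attracting skew-products have no wandering Fatou components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{skew-products, wandering domains, critical recurrence, backward stability}

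\begin{document}

\begin{abstract}
A holomorphic skew-product whose fibre maps are rational of degree at least two has no wandering Fatou component in the basin of an attracting fibre. We prove this with no assumption on the critical orbits, and so settle the wandering domain problem for attracting polynomial skew-products of $\mathbb{P}^2$. The proof rests on a lower bound, valid for every rational map, for the radii of small discs that follow an orbit near the Julia set. The same bound shows that every rational map is weakly backward Lyapunov stable.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the Fatou components of holomorphic skew-products of two complex variables in the basin of an attracting fibre.

By Sullivan's theorem \cite{Su}, every Fatou component of a rational map is eventually periodic. In dimension two this is false. Astorg, Buff, Dujardin, Peters and Raissy \cite{ABDPR} found a wandering Fatou component for a polynomial skew-product
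\[
F(z,w)=(g(z),f_z(w)).
\]
Their component lies over the basin of a parabolic fixed point of $g$. A periodic Fatou component of $g$ may also be a Siegel disc or an attracting basin, and only the attracting case persists under all perturbations of $g$. The question for that case goes back to Lilov's thesis \cite{Li}.

\begin{Problem}[see \cite{PV,PS,JS}]
Can a polynomial skew-product have a wandering Fatou component in the basin of an attracting invariant fibre?
\end{Problem}

Two theorems point to a negative answer. Lilov \cite{Li} proved that \emph{there is no such component if the fibre is super-attracting}. Ji and Shen \cite{JS} proved that \emph{there is none, for any attracting multiplier, if $F$ is unicritical}, in the sense that the critical curve has a unique, transversal intersection with the fibre. They also treat maps with several critical points under additional assumptions.

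Other results restrict the multiplier or the map $p$ induced on the invariant fibre. Peters and Smit \cite{PS} excluded wandering components when $p$ is subhyperbolic. Ji did so when the multiplier is small in terms of $p$ \cite{Ji1}, and when $p$ satisfies non-uniform hyperbolicity conditions \cite{Ji2}. In the other direction, Peters and Vivas \cite{PV} constructed attracting skew-products with wandering \emph{vertical discs} on which the iterates are normal. So the problem cannot be solved one fibre at a time. To our knowledge the general case has remained open. The difficulty is that orbits may return very close to the critical set.

We answer the question in the negative (Theorem~\ref{ThA} and Corollary~\ref{CorPoly}). Nothing is assumed about the number, the multiplicities or the recurrence of the critical points, and the fibre maps may be rational.

The method has a parallel in Solano's work \cite{So} on real skew-products, where absolutely continuous invariant measures are obtained without a slow recurrence hypothesis. Solano treats the skew-product as a sequence of one dimensional maps. He follows the size $r_n$ of a neighbourhood of the $n$-th iterate, rather than the distance from that iterate to the critical set. While $r_n$ is small, only the visits to a small neighbourhood of the critical set matter. These visits are rare, and each has a bounded cost, however deep it is. He concludes that $r_n$ cannot stay small for typical points.

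Like Solano, we work with the sequence of fibre maps. For us $r_n$ is the radius of a maximal vertical disc of normality, and a visit costs a bounded power of the radius instead of a bounded number of branches. The positive Lyapunov exponent assumed in \cite{So} is not available, and our proof rests on two arguments. The first is Theorem~\ref{ThB}: for a single rational map, all the visits together cost one fixed power, up to a subexponential factor. This extends estimates of Denker, Przytycki and Urba\'nski \cite{DPU} and of Levin, Przytycki and Shen \cite{LPS}, whose methods were brought to the present problem in \cite{Ji1} and \cite{JS}. The second argument carries Theorem~\ref{ThB} from the invariant fibre to almost every fibre through a wandering component. The idea of working on almost every fibre appears in \cite{PS,JS}.

\subsection{Organization of the paper}
Section~\ref{Statements} states the results and Section~\ref{Prelim} collects elementary estimates. Theorem~\ref{ThB} is proved in Section~\ref{Chains}. Section~\ref{Conseq} derives backward stability from it and describes the Fatou components that meet the invariant fibre. In Section~\ref{Discs} we show that, in a wandering component, the radii $r_n$ would be exponentially small. In Section~\ref{Final} we show that they cannot be, which proves Theorem~\ref{ThA}.

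\section{Statement of the results}\label{Statements}

Distances, open discs $B(w,\rho)$ and norms of derivatives $|f'|$ on the Riemann sphere $\sph$ refer to the spherical metric, normalized to have diameter $1$.

\subsection{Attracting skew-products}
Let $X$ be a Riemann surface. We consider holomorphic maps
\[
F:X\times\sph\to X\times\sph,\qquad F(z,w)=(g(z),f_z(w)),
\]
such that:
\begin{enumerate}
\item[$(F_1)$] $g$ is not constant and has a fixed point $o$, with $|g'(o)|<1$, which attracts every point of $X$;
\item[$(F_2)$] the rational maps $f_z$ have degree $d\ge2$.
\end{enumerate}
Put $p=f_o$. The Fatou set of $F$ is the largest open set on which the iterates of $F$ form a normal family.

\begin{MainThe}\label{ThA}
Let $F$ satisfy $(F_1)$ and $(F_2)$. Every Fatou component of $F$ is mapped by some iterate into a Fatou component which contains $\{o\}\times U$, where $U$ is a periodic Fatou component of $p$. In particular, $F$ has no wandering Fatou component.
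\end{MainThe}

For polynomial maps of $\C^2$, normality allows locally uniform divergence to infinity, as usual.

\begin{Cor}\label{CorPoly}
Let $F(z,w)=(g(z),P(z,w))$ be a polynomial map, with $g$ not constant and $P$ of degree $d\ge2$ in $w$. Consider an attracting cycle of $g$ on which the coefficient of $w^d$ has no zero. Then every Fatou component of $F$ over the basin of this cycle is eventually periodic.
\end{Cor}

\begin{Rem}
The condition on the coefficient of $w^d$ is automatic if $F$ extends to an endomorphism of $\mathbb{P}^2$. When the cycle is super-attracting, the corollary is Lilov's theorem.
\end{Rem}

\subsection{Small discs along orbits of a rational map}
Let $p$ be any rational map of degree $d\ge2$, with Julia set $J$, and put $d_J(w)=\dist(w,J)$. Let $\crit$ be the set of critical points of $p$ in $J$, and let $\ell_c$ be the local degree of $p$ at $c$. We set
\[
M=\#\crit,\qquad N=\prod_{c\in\crit}\ell_c ,
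\]
with $N=1$ if $\crit$ is empty. For a rational map $f$ let
\[
L_f(w,\rho)=\sup\{|f'(u)|:u\in B(w,\rho)\},\qquad L=L_p .
\]
Thus $f$ maps $B(w,\rho)$ into the disc of radius $\rho L_f(w,\rho)$ about $f(w)$. The next theorem bounds the result of iterating this rule. The factors $\theta_j$ allow a loss at each step.

\begin{MainThe}\label{ThB}
For every $\eta>0$ there are $\rho_*>0$ and $\tau>0$ with the following property. Let $a_j=p^j(a_0)$ satisfy $d_J(a_j)\le\rho_*$ for $0\le j\le n$. Let $\rho_0,\dots,\rho_n\in(0,\rho_*]$ and $\theta_0,\dots,\theta_{n-1}\in(0,1]$ satisfy
\[
\rho_{j+1}\ge\theta_j\,\rho_j\,L(a_j,\rho_j)\qquad(0\le j<n).
\]
Then
\[
\rho_n\ge\tau\,e^{-\eta n}\,(\theta_0\cdots\theta_{n-1}\,\rho_0)^N .
\]
\end{MainThe}

\begin{Rem}
The exponent $N$ cannot be lowered when all points of $\crit$ lie on one orbit. If $\crit=\{c\}$, take $a_0=c$ and $\rho_{j+1}=\rho_jL(a_j,\rho_j)$, and let $\rho_0\to0$. One recovers the theorem of \cite{LPS} that the lower Lyapunov exponent of $p(c)$ is non-negative.
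\end{Rem}

\begin{Cor}\label{CorBack}
For every $\eta>0$ there is $C>0$ such that, for all $y\in J$, $t>0$ and $n\ge0$, every component of $p^{-n}(B(y,t))$ has diameter at most $Ce^{\eta n}t^{1/N}$.
\end{Cor}

A bound of this form with \emph{some} exponential rate is proved in \cite{DPU}. Here the rate is arbitrarily small. Hence, for each $\delta>0$, the pull-backs of order at most $n$ of $B(y,e^{-\delta n})$ have diameters tending uniformly to zero as $n\to\infty$. Przytycki \cite{P2} calls this property weak backward Lyapunov stability, and asks whether all rational maps have it.

\section{Preliminary results}\label{Prelim}

The letter $C$ denotes positive constants which may change from line to line. They never depend on the time $n$. We use basic facts on rational iteration from \cite{Mi}.

\subsection{One step of the dynamics}
Let $f$ range over a compact family of rational maps of degree $d$ which contains $p$. Let $c_1,\dots,c_{2d-2}$ be the critical points of $f$, with multiplicity, and put $\delta_f(w)=\min_i\dist(w,c_i)$. Let $\chi=\sin(\frac\pi2\dist)$ be the chordal distance. Writing $f$ in homogeneous coordinates and factoring its Jacobian into linear forms gives
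\begin{equation}\label{derivative}
|f'(w)|=\psi_f(w)\prod_{i}\chi(w,c_i).
\end{equation}
Here $\psi_f(w)$ is positive and continuous in $(f,w)$, and $\log\psi_f$ is uniformly Lipschitz. Factoring the equation $f=y$ in the same way gives
\begin{equation}\label{values}
C^{-1}\prod_{f(v)=y}\dist(u,v)\le\dist(f(u),y)\le C\prod_{f(v)=y}\dist(u,v),
\end{equation}
where preimages are counted with multiplicity.

\begin{Le}\label{onestep}
There are $C_0\ge1$ and $\bar\rho>0$ such that the following hold for all $f$ in the family, $w\in\sph$ and $0<\rho\le\bar\rho$.
\begin{enumerate}[(i)]
\item The quotient of $L_f(w,\rho)$ by $\prod_i\max\{\dist(w,c_i),\rho\}$ lies in $[C_0^{-1},C_0]$.
\item If $\delta_f(w)>0$, then $L_f(w,\rho)\le\exp(C_0\rho/\delta_f(w))\,|f'(w)|$.
\item Put
\[
\theta_f(w,\rho)=\exp\bigl(-C_0\min\{1,\rho/\delta_f(w)\}\bigr),
\]
and let $B'$ be the disc of radius $\theta_f(w,\rho)\,\rho\,L_f(w,\rho)$ about $f(w)$. The component of $f^{-1}(B')$ containing $w$ lies in $B(w,\rho)$. In particular $f(B(w,\rho))\supset B'$.
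\end{enumerate}
\end{Le}

\begin{proof}
Item (ii) and the upper bound in (i) follow from \eqref{derivative}. For the lower bound, evaluate \eqref{derivative} at a point of $B(w,\rho)$ whose distance to every $c_i$ is at least $\rho/C$.

For (iii) it suffices to find a circle about $w$, of radius at most $\rho$, whose image misses $B'$. Some circle of radius between $\rho/2$ and $\rho$ stays at distance at least $\rho/C$ from the $d$ preimages of $f(w)$. For $u$ on this circle and $u'\in B(w,2\rho)$, \eqref{values} gives $\dist(f(u'),f(w))\le C\dist(f(u),f(w))$. By Cauchy's estimate, $\rho L_f(w,\rho)\le C\dist(f(u),f(w))$. This is enough when $\rho/\delta$ is bounded below, where $\delta=\delta_f(w)$.

If $\rho/\delta$ is small, rotate the source and target so that $w=f(w)=0$. By (ii), $|f'|\le C|f'(0)|$ on $B(0,\bar\rho\delta)$, so $|f''|\le C|f'(0)|/\delta$ on $B(0,\rho)$. On the circle of radius $\rho$, Taylor's formula gives $\dist(f(u),0)\ge(1-C\rho/\delta)\rho|f'(0)|$. Now use (ii) and enlarge $C_0$.
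\end{proof}

\subsection{Visits to the critical set are rare}
Let $\Gamma\ge2$ be an upper bound for $|p'|$. The following is a pseudo-orbit version of a lemma of Przytycki \cite{P1}.

\begin{Le}\label{rare}
Let $c\in\crit$, $t>0$ and $m\ge1$. Suppose that $\dist(p(u_j),u_{j+1})\le t$ for $0\le j<m$, and that $u_0$ and $u_m$ are within distance $t$ of $c$. Then $\Gamma^{2m}t\ge1/C$.
\end{Le}

\begin{proof}
We have $\dist(p^m(c),c)\le s:=3\Gamma^mt$. Since $c$ is critical, $p^m$ maps $B(c,2s)$ into $B(c,s+C\Gamma^ms^2)$. If $\Gamma^{2m}t$ were small, $p^m$ would map the small disc $B(c,2s)$ into itself. By Montel's theorem this contradicts $c\in J$.
\end{proof}

Consequently, among $n$ consecutive points of such a pseudo-orbit, the number within distance $t$ of $\crit$ is at most
\begin{equation}\label{count}
M\Bigl(1+\frac{Cn}{\log(1/t)}\Bigr),
\end{equation}
provided $t$ is small.

\subsection{Local form of the skew-product}\label{local}
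Let $F$ be as in Theorem~\ref{ThA}. We choose a coordinate with $o=0$ in which $F$ is holomorphic near $\overline\D\times\sph$, where $\D$ is the unit disc, and
\begin{equation}\label{normalization}
|g(z)|\le\lambda|z|,\qquad |f_z'|\le\Gamma,\qquad \dist(f_z(w),p(w))\le\Gamma|z|
\end{equation}
for $z\in\overline\D$. Here $0<\lambda<1$, and $\Gamma$ is enlarged if necessary. Lemma~\ref{onestep} is applied to the family $\{f_z:z\in\overline\D\}$. We write $F^n(z,w)=(z_n,w_n)$, with $w_n=w_n(z,w)$. The map $F$ has discrete fibres, so it is open and sends its Fatou set into itself.

\section{Chains of discs}\label{Chains}

We first reduce Theorem~\ref{ThB} to a lemma on chains of discs. The lemma follows from three claims, which are proved at the end of the section.

\subsection{Proof of Theorem \ref{ThB}}
Choose $b\in(0,1/2)$ and $C_1\ge1$, depending only on $p$, such that the discs $B(c,b)$, $c\in\crit$, are disjoint and
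\begin{equation}\label{nearc}
C_1^{-1}\le\frac{L(a,\rho)}{\max\{\dist(a,c),\rho\}^{\ell_c-1}}\le C_1,
\qquad \dist(p(a),p(c))\le C_1\dist(a,c)^{\ell_c}
\end{equation}
for $a\in B(c,b)$ and $0<\rho\le b$. Put
\[
H=2^N,\qquad \Lambda=2C_1(4H^2)^d .
\]
Given $0<\beta\le b$ and $0<R\le b/(4H^2)$, let $V=\bigcup_{c\in\crit}B(c,\beta)$ and
\[
\Phi(a,\rho)=
\begin{cases}
\Lambda\,\rho\,\max\{\dist(a,c),\rho\}^{\ell_c-1}&\text{if }a\in B(c,\beta),\ c\in\crit,\\
\rho\,L(a,R)&\text{if }a\notin V.
\end{cases}
\]

\begin{Def}
A \emph{chain} of length $n$ is a sequence $(a_j,\rho_j)_{0\le j\le n}$ with $0<\rho_j\le R$ and $d_J(a_j)\le R/(2H)$, such that
\begin{equation}\label{chain}
\dist(p(a_j),a_{j+1})+\Phi(a_j,\rho_j)\le\rho_{j+1}\qquad(0\le j<n).
\end{equation}
The chain \emph{hits} $c\in\crit$ at a time $j<n$ if $a_j\in B(c,\beta)$ and $\dist(a_j,c)\le H\rho_j$.
\end{Def}

The centres of a chain need not form an orbit. Since $\Phi(a,\rho)\ge\rho L(a,\rho)$ for $\rho\le R$, each disc $B(a_j,\rho_j)$ is mapped by $p$ into the next one.

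\begin{Le}\label{mainlemma}
There is $\tau_0>0$, depending on $p$ and $R$, such that every chain satisfies $\rho_n\ge\tau_0\rho_0^N$.
\end{Le}

\begin{proof}[Proof of Theorem \ref{ThB}, assuming Lemma \ref{mainlemma}]
Put $\omega(a)=\Lambda C_1$ for $a\in V$ and $\omega(a)=e^{\eta/(2N)}$ otherwise. The constant $\Lambda C_1$ does not depend on $\beta$. So by \eqref{count} we can choose $\beta$ such that, along every orbit,
\[
\omega(a_0)\cdots\omega(a_{n-1})\le(\Lambda C_1)^Me^{\eta n/N}.
\]
Next choose $R$ so small that $L(a,R)\le e^{\eta/(2N)}|p'(a)|$ whenever $a\notin V$ and $d_J(a)\le R$. Put $\rho_*=R/(2H)$. Then $\Phi(a,\rho)\le\omega(a)\rho L(a,\rho)$ if $d_J(a)\le\rho_*$ and $\rho\le\rho_*$.

Given $a_j$, $\rho_j$ and $\theta_j$ as in the theorem, set
\[
s_j=\rho_j\prod_{i=j}^{n-1}\frac{\theta_i}{\omega(a_i)}\le\rho_j .
\]
Then $\Phi(a_j,s_j)\le\omega(a_j)s_jL(a_j,\rho_j)\le s_{j+1}$, so $(a_j,s_j)$ is a chain. The lemma gives $\rho_n=s_n\ge\tau_0s_0^N$. This is the assertion, with $\tau=\tau_0(\Lambda C_1)^{-MN}$.
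\end{proof}

\subsection{Shortening and enlarging a chain}

\begin{Cla}\label{claimlarge}
There is $\tau_0>0$ such that $\rho_n\ge\tau_0$ for every chain in which some $\rho_j\ge R/H$.
\end{Cla}

\begin{Cla}\label{claimshort}
If a chain hits the same critical point twice, there is a shorter chain with the same first and last radii.
\end{Cla}

\begin{Cla}\label{claimdouble}
Suppose that a chain hits each critical point at most once and that all its radii are less than $R/H$. Then there is a chain of the same length with first radius $2\rho_0$ and last radius at most $2^N\rho_n$.
\end{Cla}

\begin{proof}[Proof of Lemma \ref{mainlemma}]
Take $\tau_0$ from Claim~\ref{claimlarge}, and call a chain \emph{bad} if $\rho_n<\tau_0\rho_0^N$. Suppose there is a bad chain, and take one of minimal length. By Claim~\ref{claimlarge} all its radii are less than $R/H$. By Claim~\ref{claimshort} it hits each critical point at most once. Claim~\ref{claimdouble} then gives a bad chain of the same length whose first radius is twice as large. Repeating this, we obtain chains with arbitrarily large first radius, which is impossible.
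\end{proof}

\subsection{Proof of the claims}

\begin{proof}[Proof of Claim \ref{claimlarge}]
There are finitely many discs centred on $J$ such that every disc of radius $R/(2H)$ centred on $J$ contains one of them. All high iterates of each of these discs contain $J$. So all their iterates have diameter at least some $2\tau_0>0$. If $\rho_j\ge R/H$, then $B(a_j,\rho_j)$ contains one of the discs, and $B(a_n,\rho_n)$ contains an iterate of it.
\end{proof}

\begin{proof}[Proof of Claim \ref{claimshort}]
Let the chain hit $c$ at times $i<k<n$, and write $\ell=\ell_c$. We first show that
\begin{equation}\label{grow}
\rho_k\ge2H\rho_i .
\end{equation}
Let $W=B(c,4H^2\rho_i)$, which contains $a_i$. By \eqref{nearc}, every $u\in W$ satisfies
\[
\dist(p(u),p(a_i))<2C_1(4H^2\rho_i)^\ell\le\Lambda\rho_i^\ell\le\Phi(a_i,\rho_i).
\]
Hence $p(W)\subset B(a_{i+1},\rho_{i+1})$, and $p^{k-i}(W)\subset B(a_k,\rho_k)\subset B(c,2H\rho_k)$. If \eqref{grow} failed, $p^{k-i}$ would map $W$ into itself, contradicting $c\in J$.

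By \eqref{nearc} and \eqref{grow},
\[
\dist(p(a_i),p(a_k))+\Phi(a_i,\rho_i)\le2C_1(H\rho_k)^\ell+\Lambda(H\rho_i)^\ell\le\Lambda\rho_k^\ell\le\Phi(a_k,\rho_k).
\]
With \eqref{chain} at time $k$, this gives $\dist(p(a_i),a_{k+1})+\Phi(a_i,\rho_i)\le\rho_{k+1}$. So deleting the terms with indices $i+1,\dots,k$ leaves a chain.
\end{proof}

\begin{proof}[Proof of Claim \ref{claimdouble}]
Put $\sigma_0=2$. Let $\sigma_{j+1}=\sigma_j^{\ell_c}$ if the chain hits $c$ at time $j$, and $\sigma_{j+1}=\sigma_j$ if there is no hit. Then $\sigma_j\le2^N=H$ for all $j$. At a time with no hit, $\Phi(a_j,\cdot)$ is linear on $(0,H\rho_j]$. So at all times
\[
\Phi(a_j,\sigma_j\rho_j)\le\sigma_{j+1}\Phi(a_j,\rho_j).
\]
It follows that $(a_j,\sigma_j\rho_j)$ is a chain.
\end{proof}

\section{Consequences of Theorem \ref{ThB}}\label{Conseq}

\subsection{Proof of Corollary \ref{CorBack}}
The factor $\sigma$ in the next lemma leaves room for the perturbations in Section~\ref{Discs}.

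\begin{Le}\label{inner}
For every $\eta>0$ there are $\rho_*,\tau'>0$ and $\sigma>1$ with the following property. Let $a_j=p^j(a_0)$ satisfy $d_J(a_j)\le\rho_*$ for $0\le j\le m$, and let $0<\rho_0\le\rho_*$. Then there are radii $\rho_j\ge\tau'e^{-\eta j}\rho_0^N$, $1\le j\le m$, such that for every $j<m$ the component of $p^{-1}(B(a_{j+1},\sigma\rho_{j+1}))$ containing $a_j$ lies in $B(a_j,\rho_j)$.
\end{Le}

\begin{proof}
Take $\rho_*$ and $\tau$ from Theorem~\ref{ThB} applied with $\eta/2$. We may decrease $\rho_*$, and we assume $\rho_*\le\bar\rho$. Put $\sigma=e^{\eta/(4N)}$ and define
\[
\theta_j=\sigma^{-1}\theta_p(a_j,\rho_j),\qquad \rho_{j+1}=\min\{\rho_*,\ \theta_j\rho_jL(a_j,\rho_j)\}.
\]
The inclusions follow from Lemma~\ref{onestep}(iii).

If $\delta_p(a_j)\ge\sqrt{\rho_*}$, then $\theta_p(a_j,\rho_j)\ge\exp(-C_0\sqrt{\rho_*})$. At the other times $a_j$ is within $\sqrt{\rho_*}$ of $\crit$, and $\theta_p(a_j,\rho_j)\ge e^{-C_0}$. By \eqref{count}, if $\rho_*$ is small, any product of $k$ consecutive factors $\theta_j$ is at least $e^{-C_0M}e^{-\eta k/(2N)}$.

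Given $j$, let $i\le j$ be the last index such that $i=0$ or $\rho_i=\rho_*$. Then $\rho_i\ge\rho_0$. Theorem~\ref{ThB}, applied between the times $i$ and $j$, gives $\rho_j\ge\tau e^{-C_0MN}e^{-\eta j}\rho_0^N$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorBack}]
A component of $p^{-n}(B(y,t))$ contains a point $a_0\in J$ with $p^n(a_0)=y$. We may assume $n\ge1$. Put $\rho_0=(te^{\eta n}/\tau')^{1/N}$. If $\rho_0\le\rho_*$, Lemma~\ref{inner} shows that the component lies in $B(a_0,\rho_0)$. Otherwise its diameter is at most $1\le\rho_0/\rho_*$.
\end{proof}

Let $w\notin J$. Apply the corollary with $y\in J$ nearest to $p^n(w)$ and $t=2d_J(p^n(w))$. The component containing $w$ meets $J$. Hence, for every $\eta>0$, there is $C_\eta$ independent of $w$ such that
\begin{equation}\label{subexp}
d_J(p^n(w))\ge C_\eta^{-1}e^{-\eta n}d_J(w)^N\qquad(n\ge0).
\end{equation}

\subsection{Fatou components that meet the invariant fibre}
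We return to the skew-product of Subsection~\ref{local}. For polynomial $p$, Lilov \cite{Li} showed that the Fatou components of $p$ bulge to Fatou components of $F$; see also \cite{Ji1} for estimates of their width. We need the following form of this fact.

\begin{Le}\label{bulge}
There is $\tau_1\in(0,1)$ such that the open set
\[
\Bu=\{(z,w):|z|<\tau_1d_J(w)^N\}
\]
lies in the Fatou set of $F$, and $d_J(w_n)\ge C^{-1}d_J(p^n(w))$ for $(z,w)\in\Bu$ and $n\ge0$.
\end{Le}

\begin{proof}
If $J=\sph$, then $\Bu$ is empty. Otherwise, give each component of $\sph\setminus J$ its hyperbolic metric, which $p$ does not expand. Julia sets are uniformly perfect \cite{MR}, so the density of this metric is uniformly comparable to $1/d_J$ \cite{BP}. In particular $d_J$ changes by a bounded factor between points at hyperbolic distance at most $1$.

Let $(z,w)\in\Bu$, and let $h_n$ be the hyperbolic distance from $w_n$ to $p^n(w)$. If $h_n\le1$, then \eqref{subexp} gives
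\[
d_J(p(w_n))\ge C^{-1}d_J(p^{n+1}(w))\ge C^{-1}\lambda^{n/2}d_J(w)^N .
\]
Also $\dist(w_{n+1},p(w_n))\le\Gamma\lambda^n\tau_1d_J(w)^N$. So $h_{n+1}\le h_n+C\tau_1\lambda^{n/2}$ if $\tau_1$ is small. As $h_0=0$, we get $h_n\le1$ for all $n$ when $\tau_1$ is small enough. This proves the inequality. The maps $w_n$ omit $J$ on $\Bu$, so they form a normal family there.
\end{proof}

Let $\E$ be the set of points of $\D\times\sph$ whose orbit never enters $\Bu$. On $\E$ we have
\begin{equation}\label{closeJ}
d_J(w_n)^N\le|z_n|/\tau_1\qquad(n\ge0).
\end{equation}
Outside $\E$, Lemma~\ref{bulge} and \eqref{subexp} show that $d_J(w_n)$ does not decay exponentially. Therefore
\begin{equation}\label{charE}
\E=\{(z,w)\in\D\times\sph:\ d_J(w_n)\to0\text{ exponentially fast}\}.
\end{equation}

\section{Normal discs in $\E$}\label{Discs}

A \emph{normal disc in $\E$} is a holomorphic map $\varphi$ from a disc to $\D\times\sph$, with image in $\E$, such that the maps $h_j=w_j\circ\varphi$ form a normal family.

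\subsection{Normal discs are thin}

\begin{Le}\label{constant}
For a normal disc in $\E$, $\diam h_j(K)\to0$ for every compact subset $K$ of its domain.
\end{Le}

\begin{proof}
Let $h$ be a limit of a subsequence of $(h_j)$. It takes values in $J$. Since $f_{z_j}\to p$, all the maps $p^i\circ h$ are also such limits, so they form a normal family. If $h$ were not constant, the iterates of $p$ would be normal near some value of $h$. This is impossible.
\end{proof}

\begin{Pro}\label{thin}
There is $\hat\rho>0$ such that the following holds for $0<\rho\le\hat\rho$. If $\zeta:B(v,\rho)\to\D$ is holomorphic and $|\zeta|\le\rho^{N+1}$, then $t\mapsto(\zeta(t),t)$ is not a normal disc in $\E$.
\end{Pro}

\begin{proof}
Suppose that it is. We use the constants of Lemma~\ref{inner} for $e^{-\eta}=\lambda$. Fix $a\in B(v,\rho/4)$ and put $a_j=p^j(a)$. We show by induction that
\begin{equation}\label{cover}
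a_m\in h_m(B(v,\rho/2))\qquad(m\ge0).
\end{equation}
This is clear for $m=0$. Assume it for all indices below $m$. By \eqref{closeJ}, $d_J(a_j)\le(\rho^{N+1}/\tau_1)^{1/N}$ for $j<m$, and $d_J(a_m)\le\Gamma d_J(a_{m-1})$. So Lemma~\ref{inner} applies with $\rho_0=\rho/8$ if $\hat\rho$ is small. It gives radii $\rho_j\ge\tau'\lambda^j(\rho/8)^N$.

For complex $s$ with $|s|<2$ and $t\in B(v,\rho)$, put $u_j(s,t)=w_j(s\zeta(t),t)$. If $\hat\rho$ is small, independently of $m$, then
\begin{equation}\label{error}
\dist(u_{j+1},p(u_j))\le2\Gamma\lambda^j\rho^{N+1}<(\sigma-1)\rho_{j+1}\qquad(j<m).
\end{equation}
Let $Z$ be the connected component of the analytic set $\{u_m=a_m\}$ which contains $(0,a)$. Each set $u_j(Z)$ is connected and contains $a_j$. By \eqref{error}, Lemma~\ref{inner} and descending induction on $j$, we have $u_j(Z)\subset B(a_j,\rho_j)$. For $j=0$ this says that $t\in B(a,\rho/8)$ on $Z$.

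Hence the projection of $Z$ to the disc $|s|<2$ has closed image, and $Z$ contains no slice $\{s\}\times B(v,\rho)$. Analytic sets are locally connected, so $Z$ is open in $\{u_m=a_m\}$. By Hurwitz's theorem the image of the projection is therefore open as well. So it contains $s=1$, which proves \eqref{cover}.

By \eqref{cover} and Lemma~\ref{constant}, $\diam p^m(B(v,\rho/4))\to0$. Thus $v\notin J$. But \eqref{cover} and \eqref{closeJ} show that $d_J(p^m(v))$ decays exponentially, contrary to \eqref{subexp}.
\end{proof}

\subsection{The radii $r_n$}
Let $r(z,w)$ be the supremum of the $\rho\le1$ such that the vertical disc $\{z\}\times B(w,\rho)$ is a normal disc in $\E$. If there is no such disc, put $r(z,w)=0$. Along the orbit of a point with $r(z,w)>0$ we write
\begin{gather*}
r_n=r(z_n,w_n),\qquad x_n=\log(1/r_n),\qquad \delta_n=\delta_{f_{z_n}}(w_n),\\
L_n(\rho)=L_{f_{z_n}}(w_n,\rho),\qquad \theta_n(\rho)=\theta_{f_{z_n}}(w_n,\rho).
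\end{gather*}
The fibre maps are open, so any disc contained in the image of a vertical normal disc in $\E$ is again one. Hence $r_n>0$. For large $n$, Proposition~\ref{thin} with constant $\zeta$ gives
\begin{equation}\label{upper}
r_n\le|z_n|^{1/(N+1)},
\end{equation}
and Lemma~\ref{onestep}(iii) gives
\begin{equation}\label{recursion}
r_{n+1}\ge\theta_n(r_n)\,r_n\,L_n(r_n).
\end{equation}
By Lemma~\ref{onestep}(i), it follows that
\begin{equation}\label{cost}
x_{n+1}\le x_n+(2d-2)\min\{x_n,\log(1/\delta_n)\}+C .
\end{equation}
So a visit to the critical set, however deep, multiplies $x_n$ by at most $2d-1$, up to an additive constant.

\begin{Le}\label{nearhit}
If $r(z,w)>0$, then $g'(0)\ne0$, and $\delta_n\le n^2r_n$ for infinitely many $n$.
\end{Le}

\begin{proof}
Fix a small $t>0$. For large $n$, the inequality $\delta_n<t$ implies that $w_n$ is within $2t$ of $\crit$. By \eqref{count}, the upper density of these times tends to zero with $t$. Then \eqref{cost} shows that $x_n$ grows subexponentially. If $g'(0)=0$, however, \eqref{upper} gives $x_n\ge2^n/C$ for large $n$. So $g'(0)\neq0$.

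Suppose now that $\delta_j>j^2r_j$ for all $j\ge n$, with $n$ large. Put $R_n=2r_n$ and $R_{j+1}=R_jL_j(R_j)$. As long as $R_j\le4r_j$, Lemma~\ref{onestep}(ii) and \eqref{recursion} give
\[
R_{j+1}/r_{j+1}\le\exp(5C_0j^{-2})\,R_j/r_j .
\]
Hence $R_j\le4r_j$ for all $j\ge n$. By \eqref{upper}, the images of $\{z_n\}\times B(w_n,2r_n)$ have exponentially small diameters. By \eqref{charE}, this is a normal disc in $\E$, contrary to the definition of $r_n$.
\end{proof}

\section{Absence of wandering components}\label{Final}

Theorem~\ref{ThA} will follow from the next statement.

\begin{Pro}\label{noopen}
No non-empty open subset of the Fatou set of $F$ is contained in $\E$.
\end{Pro}

We argue by contradiction, and suppose that $W$ is such a set. At its points $r>0$, so $g'(0)\ne0$ by Lemma~\ref{nearhit}. We linearize $g$. By Puiseux's theorem, after replacing $z$ by a $q$-th root, the critical points of $f_z$ become holomorphic functions of $z$ near $0$. The new skew-product has the same map $p$, and its multiplier is a $q$-th root of the old one. By \eqref{charE}, a forward image of $W$ lifts to an open set of the same kind for the new map. After rescaling, we may therefore assume that:
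\begin{itemize}
\item $g(z)=\alpha z$ with $|\alpha|=\lambda$, and \eqref{normalization} holds;
\item the critical points of $f_z$, with multiplicity, are given by maps $c_1(z),\dots,c_{2d-2}(z)$ which are holomorphic near $\overline\D$.
\end{itemize}

Fix $w$ and discs $D\Subset D'\Subset\D$ with $\overline{D'}\times\{w\}\subset W$. From now on $w_n(z)$ stands for $w_n(z,w)$. Define $\varepsilon$, $\kappa$ and $\nu$ by
\[
\varepsilon=\frac{\log(1/\lambda)}{3(N+1)},\qquad \kappa=\frac\varepsilon2,\qquad \Gamma^{\nu}=e^{\kappa/8}.
\]

\begin{Le}\label{small}
For all large $n$ and all $z\in D$, the numbers $r_n$, $d_J(w_n(z))$ and $\diam w_n(D)$ are at most $e^{-\varepsilon n}$.
\end{Le}

\begin{proof}
The first two bounds follow from \eqref{upper} and \eqref{closeJ}. By Lemma~\ref{constant}, $\diam w_n(D')\to0$. Let $z\in D$ and $s=|w_n'(z)|>0$. Cauchy's estimate bounds the second derivative of $w_n$ in a chart centred at $w_n(z)$. So $w_n$ has an inverse branch $\xi$ on $B(w_n(z),s^2/C)$, with values in $D'$. The map $t\mapsto(\alpha^n\xi(t),t)$ is a normal disc in $\E$. Proposition~\ref{thin} gives $s^2/C\le\lambda^{n/(N+1)}$ for large $n$, and the third bound follows.
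\end{proof}

\subsection{Critical orbits on almost every fibre}
Given $n$ and an index $i$, we follow the critical point $c_i$ from time $n$. For $j\ge n$ put
\[
u_j(z)=w_{j-n}\bigl(\alpha^nz,c_i(\alpha^nz)\bigr),\qquad a_j=u_j(0)=p^{j-n}(c_i(0)).
\]
These maps are holomorphic on the exponentially large disc $|z|<\lambda^{-n}$. This lets us compare their values on $D$ with their values at $0$, by an inequality of Remez type.

\begin{Le}\label{remez}
Given $\gamma,A>0$ there is $k$ such that the following holds for large $n$. Let $\phi$ be holomorphic with $|\phi|\le1$ on $|z|\le e^{\gamma n}$, and let $E\subset\D$ have area at least $n^{-5}$. Then
\[
\sup_\D|\phi|\le n^k\sup_E|\phi|+e^{-An}.
\]
\end{Le}

\begin{proof}
For some $q$ depending only on $\gamma$ and $A$, the Taylor polynomial $P$ of $\phi$ of order $q$ satisfies $|\phi-P|\le e^{-(A+1)n}$ on $\D$. The discs of radius $n^{-3}$ about the roots of $P$ have total area less than $n^{-5}$. So some $z_*\in E$ lies outside them. Comparing linear factors gives $\sup_\D|P|\le(1+2n^3)^q|P(z_*)|$, which is also true if $P=0$. The lemma follows.
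\end{proof}

\begin{Le}\label{transfer}
Almost every $z\in D$ has the following property. For all positive integers $Q$ and $A$ there are $k$ and $n_0$ such that, whenever $n_0\le n\le m\le Qn$ and an index $i$ satisfy
\begin{equation}\label{follow}
\dist(u_j(z),w_j(z))\le e^{-\kappa n}\qquad(n\le j\le m),
\end{equation}
we have, for $n\le j\le m$ and every index $l$,
\begin{align}
\dist(a_j,w_j(z))&\le2e^{-\kappa n/4},\label{transfer1}\\
\dist(a_j,c_l(0))&\le n^k\dist(u_j(z),c_l(z_j))+e^{-An}.\label{transfer2}
\end{align}
\end{Le}

\begin{proof}
There are countably many pairs $(Q,A)$, so we fix one. For given $n$, $m$ and $i$, with $n$ large, let $E$ be the set of $z\in D$ satisfying \eqref{follow}. We shall show that the conclusion fails on a subset of $E$ of area at most $n^{-3}$. There are $O(n)$ pairs $(m,i)$ for each $n$, so the Borel--Cantelli lemma then completes the proof.

We may assume that $E$ has area greater than $n^{-3}$. By Lemma~\ref{small},
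\begin{equation}\label{smallE}
\diam u_j(E)\le3e^{-\kappa n}\qquad(n\le j\le m).
\end{equation}
We claim that, for some $\gamma>0$ independent of $n$, $m$ and $i$,
\begin{equation}\label{extension}
\dist(u_j(z),a_j)\le e^{-\kappa n/4}\qquad\text{for }|z|\le e^{\gamma n}
\end{equation}
and $n\le j\le m$. Start with $\gamma=\frac12\log(1/\lambda)$. For this or any smaller value we have $|z_j|\le\lambda^{n/2}\le e^{-\varepsilon n}$ when $|z|\le e^{\gamma n}$ and $j\ge n$. In particular \eqref{extension} holds for $j=n$.

Suppose that \eqref{extension} holds at a time $j\le m$. Rotate the sphere so that $a_j=0$, and regard $u_j$ as a complex function. Apply Lemma~\ref{remez} to $u_j-u_j(z_*)$, where $z_*\in E$. By \eqref{smallE}, and since $u_j(0)=0$, we get $|u_j|\le n^Ce^{-\kappa n}$ on $\D$. The three circles theorem then gives $|u_j|\le n^Ce^{-5\kappa n/8}$ on $|z|\le e^{\gamma n/2}$. On this smaller disc, for $j\le j'\le j+\nu n$, \eqref{normalization} yields
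\[
\dist(u_{j'}(z),a_{j'})\le\Gamma^{\nu n}\bigl(n^Ce^{-5\kappa n/8}+\Gamma e^{-\varepsilon n}\bigr)\le e^{-\kappa n/4}.
\]
So \eqref{extension} holds for $\lfloor\nu n\rfloor$ more steps, with $\gamma/2$ in place of $\gamma$. We reach $m$ after a bounded number of repetitions. This proves the claim, and hence \eqref{transfer1} on $E$.

Now fix $j$ and $l$. If $\dist(a_j,c_l(0))\ge1/8$, then \eqref{transfer2} follows at once from \eqref{extension}. Otherwise, in the same chart as before, the function $\phi(z)=u_j(z)-c_l(\alpha^jz)$ is holomorphic and bounded by $1$ on $|z|\le e^{\gamma n}$. By Lemma~\ref{remez}, for a suitable $k$ the set
\[
\{z\in\D:|\phi(0)|>n^k|\phi(z)|+2e^{-(A+1)n}\}
\]
has area less than $n^{-5}$. Outside this set \eqref{transfer2} holds with $k+1$ in place of $k$. The union of these sets over $j$ and $l$ has area $O(n^{-4})$.
\end{proof}

\subsection{A version of Theorem \ref{ThB} for the sequence of fibre maps}
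Fix a point $z\in D$ as in Lemma~\ref{transfer}. Below, $w_j$, $u_j$, $r_j$, $\delta_j$, $L_j$ and $\theta_j$ all refer to this point. Constants may depend on $z$, $Q$ and $A$.

Given $Q$ and a large $n$, call a time $j\in[n,Qn]$ \emph{deep} if $\delta_j\le e^{-\kappa n/8}$, and \emph{shallow} otherwise. At a deep time, $w_j$ is within $2e^{-\kappa n/8}$ of a critical point of $p$, and this point belongs to $\crit$ by Lemma~\ref{small}. The sequence $(w_j)_{j\ge n}$ is a pseudo-orbit of $p$ with errors at most $\Gamma\lambda^n$. So \eqref{count} gives
\begin{equation}\label{deep}
\#\{j\in[n,Qn]:j\text{ is deep}\}\le C .
\end{equation}

\begin{Le}\label{fibred}
Let $Q$ and $A$ be positive integers, let $n$ be large enough, and let $n\le m\le Qn$. Suppose that $\rho_n,\dots,\rho_m\in(0,e^{-\varepsilon n}]$ satisfy
\[
\rho_n\ge e^{-An},\qquad \delta_n\le n^2\rho_n,\qquad \rho_{j+1}\ge\theta_j(\rho_j)\,\rho_j\,L_j(\rho_j)\quad(n\le j<m).
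\]
Then $\rho_m\ge e^{-n}\rho_n^N$.
\end{Le}

\begin{proof}
By induction on $m$, we may assume that $\rho_j\ge e^{-(AN+1)n}$ for $n\le j<m$. Choose $i$ with $\dist(w_n,c_i(z_n))=\delta_n$, and consider the corresponding points $u_j$ and $a_j$. The time $n$ is deep, so $c_i(0)\in\crit$ and all $a_j$ lie in $J$.

We first check \eqref{follow}. Put $\sigma_j=\max\{1,\dist(u_j,w_j)/\rho_j\}$, so that $\sigma_n\le n^2$. As long as $\sigma_j\rho_j\le e^{-\kappa n}$, we have
\[
\sigma_{j+1}\le\sigma_j\,\frac{L_j(\sigma_j\rho_j)}{\theta_j(\rho_j)L_j(\rho_j)}\le
\begin{cases}
C\sigma_j^{2d-1}&\text{if $j$ is deep},\\
\sigma_j\exp(2C_0e^{-\kappa n/2})&\text{if $j$ is shallow},
\end{cases}
\]
by items (i) and (ii) of Lemma~\ref{onestep}. By \eqref{deep} and induction, for $n\le j\le m$,
\begin{equation}\label{shadow}
\dist(u_j,w_j)\le n^C\rho_j\le e^{-\kappa n}.
\end{equation}

We can thus apply Lemma~\ref{transfer}, with $AN+1$ in place of $A$. By \eqref{transfer2} and \eqref{shadow}, for $n\le j<m$ and all $l$,
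\[
\max\{\dist(a_j,c_l(0)),\rho_j\}\le n^C\max\{\dist(w_j,c_l(z_j)),\rho_j\}.
\]
Lemma~\ref{onestep}(i) then gives $L(a_j,\rho_j)\le n^CL_j(\rho_j)$.

At shallow times more is true. By \eqref{transfer1}, the quantities $\dist(a_j,w_j)$, $\rho_j$ and $\dist(c_l(z_j),c_l(0))$ are all at most $2e^{-\kappa n/8}\delta_j$. So \eqref{derivative} shows that $L(a_j,\rho_j)/L_j(\rho_j)\to1$ as $n\to\infty$, uniformly over shallow times. Also $\theta_j(\rho_j)\to1$ uniformly over these times.

Therefore $\rho_{j+1}\ge\theta_j'\rho_jL(a_j,\rho_j)$ with $\theta_j'\in(0,1]$, where $\theta_j'\ge n^{-C}$ at deep times and $\theta_j'=1-o(1)$ at shallow times. By \eqref{deep}, $\prod_j\theta_j'\ge e^{-o(n)}$. Theorem~\ref{ThB} with $\eta=1/(2Q)$ gives
\[
\rho_m\ge\tau e^{-n/2}e^{-o(n)}\rho_n^N\ge e^{-n}\rho_n^N .\qedhere
\]
\end{proof}

\subsection{The radii decay at most exponentially}

\begin{Le}\label{lower}
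There is a positive integer $A$ such that $r_n\ge e^{-An}$ for all large $n$.
\end{Le}

\begin{proof}
Put $Q=2(2d-1)^{2N}$ and, for large $n$, $T=(\log\Gamma+\varepsilon+1)Qn$. Call $j\in[n,Qn)$ \emph{very deep} if $\delta_j\le e^{-2T}$.

\begin{Cla}\label{verydeep}
There are at most $2N$ very deep times.
\end{Cla}

\begin{proof}
Suppose there are more, and let $i$ be the first. Put $\rho_i=e^{-2T}$ and $\rho_{j+1}=\rho_jL_j(\rho_j)$. For $i\le j\le Qn$ we have $\rho_j\le\Gamma^{Qn}e^{-2T}\le e^{-T}\le e^{-\varepsilon i}$. Lemma~\ref{fibred}, with starting time $i$, gives
\[
\rho_{Qn}\ge e^{-i}e^{-2NT}\ge e^{-(2N+1)T}.
\]
On the other hand, $L_j(\rho_j)\le C_0e^{-T}$ at very deep times, and $L_j(\rho_j)\le\Gamma$ always. So $\rho_{Qn}\le Ce^{-(2N+2)T}$, a contradiction for large $n$.
\end{proof}

\begin{Cla}\label{others}
The sum of $\log(1/\delta_j)$ over the times $j\in[n,Qn)$ which are not very deep is at most $Cn$.
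\end{Cla}

\begin{proof}
By \eqref{deep}, the deep times among them contribute at most $CT$. To treat the shallow times, cut $[n,Qn)$ into a bounded number of blocks $[i,i')$ of length at most $\nu n$. For one block, take $y_i\in J$ nearest to $w_i$ and define
\[
y_j=p^{j-i}(y_i),\qquad \rho_i=e^{-\varepsilon n},\qquad \rho_{j+1}=\rho_jL(y_j,\rho_j).
\]
By Lemma~\ref{small}, \eqref{normalization} and the choice of $\nu$, both $\dist(y_j,w_j)$ and $\rho_j$ are at most $e^{-\kappa n}$ for $i\le j\le i'$. Lemma~\ref{onestep}(i) gives $L(y_j,\rho_j)\le2C_0\delta_j$ at shallow times, and $L(y_j,\rho_j)\le C_0$ always. By Theorem~\ref{ThB} with $\eta=1$,
\[
\tau e^{-\nu n}\rho_i^N\le\rho_{i'}\le\rho_i\,(2C_0)^{\nu n}\prod_{\substack{i\le j<i'\\ j\text{ shallow}}}\delta_j .
\]
So each block contributes at most $Cn$.
\end{proof}

In \eqref{cost}, bound the minimum by $x_j$ at very deep times and by $\log(1/\delta_j)$ at the other times. The two claims give
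\begin{equation}\label{block}
x_j\le(2d-1)^{2N}(x_n+Cn)\qquad(n\le j\le Qn).
\end{equation}
By the choice of $Q$, this implies $x_{Qn}/(Qn)\le x_n/(2n)+C$. Thus $x_n/n$ is bounded along a sequence $n=Q^kn_0$. By \eqref{block} again, it is bounded for all $n$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{noopen}]
Take $A$ from Lemma~\ref{lower} and an integer $Q>(AN+1)/\varepsilon$. By Lemma~\ref{nearhit}, there are arbitrarily large $n$ with $\delta_n\le n^2r_n$. For such $n$, the radii $\rho_j=r_j$ satisfy the hypotheses of Lemma~\ref{fibred}, by \eqref{recursion} and Lemmas~\ref{small} and~\ref{lower}. Hence
\[
e^{-\varepsilon Qn}\ge r_{Qn}\ge e^{-n}r_n^N\ge e^{-(AN+1)n},
\]
which contradicts the choice of $Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA}]
Let $\Omega$ be a Fatou component of $F$. Its images are open connected subsets of the Fatou set, and by $(F_1)$ one of them meets $\D\times\sph$. By Proposition~\ref{noopen}, some $F^n(\Omega)$ contains a point $(z,w)\in\Bu$. The segment from $(z,w)$ to $(0,w)$ lies in $\Bu$, and $w\notin J$. By Lemma~\ref{bulge}, $F^n(\Omega)$ lies in the Fatou component of $F$ which contains $(0,w)$.

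By Sullivan's theorem \cite{Su}, some $p^k(w)$ belongs to a periodic Fatou component $U$ of $p$. The connected set $\{0\}\times U$ lies in $\Bu$, hence in a single Fatou component of $F$. That component is periodic and contains $F^{n+k}(\Omega)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorPoly}]
Replace $F$ by an iterate that fixes the points of the cycle. Let $X$ be a small disc about one of them, with $g(X)\Subset X$, over which the fibre maps have constant degree. The extension of $F$ to $X\times\sph$ satisfies $(F_1)$ and $(F_2)$, and the two notions of normality agree on $X\times\C$. Removing $X\times\{\infty\}$ does not disconnect a connected open set. Every Fatou component over the basin of the cycle has an image meeting $X\times\C$ for one such disc $X$, so Theorem~\ref{ThA} applies.
\end{proof}

\begin{thebibliography}{ABDPR}

\bibitem[ABDPR]{ABDPR} M. Astorg, X. Buff, R. Dujardin, H. Peters and J. Raissy, \emph{A two-dimensional polynomial mapping with a wandering Fatou component}, Ann. of Math. 184 (2016).

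\bibitem[BP]{BP} A. F. Beardon and Ch. Pommerenke, \emph{The Poincar\'e metric of plane domains}, J. London Math. Soc. 18 (1978).

\bibitem[DPU]{DPU} M. Denker, F. Przytycki and M. Urba\'nski, \emph{On the transfer operator for rational functions on the Riemann sphere}, Ergodic Theory Dynam. Systems 16 (1996).

\bibitem[J1]{Ji1} Z. Ji, \emph{Non-wandering Fatou components for strongly attracting polynomial skew products}, J. Geom. Anal. 30 (2020).

\bibitem[J2]{Ji2} Z. Ji, \emph{Non-uniform hyperbolicity in polynomial skew products}, Int. Math. Res. Not. (2023).

\bibitem[JS]{JS} Z. Ji and W. Shen, \emph{The wandering domain problem for attracting polynomial skew products}, arXiv preprint (2022).

\bibitem[LPS]{LPS} G. Levin, F. Przytycki and W. Shen, \emph{The Lyapunov exponent of holomorphic maps}, Invent. Math. 205 (2016).

\bibitem[L]{Li} K. Lilov, \emph{Fatou theory in two dimensions}, Ph.D. thesis, University of Michigan, 2004.

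\bibitem[MR]{MR} R. Ma\~n\'e and L. F. da Rocha, \emph{Julia sets are uniformly perfect}, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[M]{Mi} J. Milnor, \emph{Dynamics in one complex variable}, 3rd ed., Princeton University Press, 2006.

\bibitem[PS]{PS} H. Peters and I. M. Smit, \emph{Fatou components of attracting skew-products}, J. Geom. Anal. 28 (2018).

\bibitem[PV]{PV} H. Peters and L. R. Vivas, \emph{Polynomial skew-products with wandering Fatou-disks}, Math. Z. 283 (2016).

\bibitem[P1]{P1} F. Przytycki, \emph{Lyapunov characteristic exponents are nonnegative}, Proc. Amer. Math. Soc. 119 (1993).

\bibitem[P2]{P2} F. Przytycki, \emph{Thermodynamic formalism methods in one-dimensional real and complex dynamics}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem[So]{So} J. Solano, \emph{Non-uniform hyperbolicity and existence of absolutely continuous invariant measures}, Bull. Braz. Math. Soc. 44 (2013).

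\bibitem[Su]{Su} D. Sullivan, \emph{Quasiconformal homeomorphisms and dynamics I. Solution of the Fatou--Julia problem on wandering domains}, Ann. of Math. 122 (1985).

\end{thebibliography}

\end{document}
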